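# Moriwaki's inequality in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the divisor $\mu=(8g+4)\lambda-g\delta_0-\sum 4i(g-i)\delta_i$ on $\overline M_g$ is weakly positive over $M_g$ in every characteristic. Moriwaki proved this in characteristic zero, using a semistability property that fails in characteristic $p$. We use instead the Hodge index theorem on the square of the universal curve. It follows that Moriwaki's slope inequality holds for all semistable fibrations with smooth generic fibre. We also show that a non-isotrivial fibration can attain equality only if it is hyperelliptic. This proves Zhang's conjecture on the height of the Gross–Schoen cycle for non-isotrivial curves over function fields whose reduction is everywhere tree-like.

## §0 Introduction and Statement of Results

A linear inequality among the invariants of a semistable fibration is a divisor on $\overline M_g$ of non-negative degree on each curve meeting $M_g$. In characteristic zero Moriwaki [Moriwaki98] found all such divisors. They form the cone spanned by the boundary classes and
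$$\mu=(8g+4)\lambda-g\delta_0-\sum_{i=1}^{[g/2]}4i(g-i)\,\delta_i .$$
His main theorem is that $\mu$ is *weakly positive* over $M_g$: for every ample $\mathbb Q$-divisor $H$, some multiple of $\mu+H$ has no base point in $M_g$.

**0.1 Question.** *Is $\mu$ weakly positive over $M_g$ in positive characteristic?*

Moriwaki applies a relative Bogomolov inequality to the kernel of $H^0(\omega_C)\otimes\mathcal O_C\to\omega_C$. In characteristic $p$ this requires the kernel to be strongly semistable, which is false for some plane quartics. Cacciola, Lopez and Viviani [CLV16] point out this obstacle, and state the expectation that the results hold nonetheless. The weaker inequality $(8g+4)\lambda\ge g\delta$ of [CornalbaHarris88] and [Xiao87] is known in all characteristics [Moriwaki97]. So is the case of hyperelliptic families [Yamaki04].

We work over an algebraically closed field of arbitrary characteristic and assume $g\ge3$. (For $g=2$ the class $\mu$ is zero.)

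**0.2 Theorem.** *The divisor $\mu$ is weakly positive over $M_g$.*

**0.3 Corollary.** *Every stable family $X\to B$ of genus $g$ over a smooth projective curve, with smooth generic fibre, satisfies*
$$(8g+4)\lambda\ \ge\ g\delta_0+\sum_{i=1}^{[g/2]}4i(g-i)\,\delta_i .$$

The method also identifies the extremal families. As far as we know, the next result is new in characteristic zero too.

**0.4 Theorem.** *Let the family in (0.3) be non-isotrivial. Equality holds iff the generic fibre is hyperelliptic and no fibre is a union of two connected subcurves meeting in exactly two nodes.*

Theorem (0.2) extends the description of the cone in [Moriwaki98], and the main theorem of [CLV16], to odd characteristic.

**0.5 Corollary.** *For a $\mathbb Q$-divisor $D=a\lambda-\sum b_i\delta_i$ consider the inequalities*
$$a\ge0,\qquad ga\ge(8g+4)b_0,\qquad i(g-i)a\ge(2g+1)b_i\quad(1\le i\le[g/2]).$$
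*If they hold, $D$ is weakly positive over $M_g$. If they hold strictly, the augmented base locus of $D$ lies in the boundary. Conversely, in characteristic other than $2$, they hold (resp. hold strictly) whenever $D$ has non-negative (resp. positive) degree on every curve meeting $M_g$.*

Let $\Delta_\xi$ be the canonical Gross–Schoen cycle of a curve over a function field. Zhang [Zhang10, Conjecture 1.4.1] conjectured that in characteristic $p$ the height $\langle\Delta_\xi,\Delta_\xi\rangle$ is non-negative, and vanishes only if $\Delta_\xi$ is rationally trivial. The non-negativity is a case of the Hodge standard conjecture on a fourfold. By [Zhang10] and [Cinkir11] it would imply (0.3).

Call a stable curve *tree-like* if every node joining two distinct components is separating.

**0.6 Corollary.** *Let $X\to B$ be non-isotrivial, with smooth generic fibre $C$ and all fibres tree-like. Then $\langle\Delta_\xi,\Delta_\xi\rangle\ge0$, with equality iff $C$ is hyperelliptic. Thus Zhang's conjecture holds for $C$. In particular it holds for non-isotrivial curves whose Jacobian has good reduction everywhere.*

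*Remark.* We do not prove Zhang's conjecture for arbitrary reduction, nor the converse in (0.5) in characteristic $2$.

The proof uses two classes on $C\times C$. The class $A$ is the pullback of the theta divisor under $(x,y)\mapsto x+y$. The class $M$ is orthogonal to $A$; on a hyperelliptic curve it is the graph of the involution. In a family, the Hodge index theorem suggests that $-M^2A$ is a positive class on the base.

The idea of applying that theorem to $C\times C$ is due to Wilms [Wilms22]. Looper, Silverman and Wilms [LSW21, 6.1] used it to bound $\omega_a^2$ from below in every characteristic, with half the constant that Zhang's conjecture predicts. Our new step is to extend $M$ so that it is orthogonal to $A$ on each component of a degenerate fibre. Then $-M^2A$ is exactly a positive multiple of $\mu$. As in [Moriwaki98], weak positivity lets us compute in codimension one on the base, where the fibres have at most two components.

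We fix conventions in §1. In §2 we prove a positivity lemma for line bundles of degree zero, which is then used twice. The classes $A$ and $M$ are constructed and intersected in §3. In §4 we prove a refinement of (0.2), and in §5 we use it to prove (0.4). The last two corollaries are deduced in §6.

## §1 Notation

For a stable family $f:X\to T$ we write $\omega$ for the relative dualizing sheaf and $U\subset T$ for the locus of smooth fibres. The classes $\lambda,\delta_i$ are pulled back from the moduli stack, $\delta=\sum\delta_i$, and $\kappa=f_*(\omega^2)=12\lambda-\delta$. A node has *thickness* $\ell$ along a prime divisor $s=0$ of $T$ if its étale local equation is $xy=s^\ell$.

Divisor classes on a normal projective variety are Weil $\mathbb Q$-divisors modulo $\mathbb Q$-linear equivalence. An open set is *big* if its complement has codimension at least two. A class is determined by its restriction to such a set.

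For a flat projective morphism of relative dimension $n$, the pushforward of a product of $n+1$ line bundles is the class of a line bundle, compatibly with base change. This is the Deligne pairing; see [Ducrot05].

A class $D$ is *free* at a point $t$ if it contains an effective $\mathbb Q$-divisor missing $t$. It is *weakly positive* at $t$ if $D+H$ is free at $t$ for every ample $\mathbb Q$-divisor $H$. Adding an effective divisor that misses $t$ preserves this property. A $\mathbb Q$-Cartier class that is weakly positive at $t$ has non-negative degree on every curve through $t$. We need two further facts; compare [Moriwaki98, §1].

**1.1 Lemma.**

1. *Let $D_1,\dots,D_n$ be $\mathbb Q$-Cartier near $t$. If $D+\sum\epsilon_jD_j$ is weakly positive at $t$ for some arbitrarily small rational vectors $(\epsilon_j)$, then so is $D$.*
2. *Let $\rho:T'\to T$ be a finite surjection of normal projective varieties. If $\rho^*D$ is weakly positive at every point over $t$, then $D$ is weakly positive at $t$.*

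*Proof.* For (1), the classes $mH\pm D_j$ are free at $t$ for $m\gg0$. Hence $H-\sum\epsilon_jD_j$ is free at $t$ for small $\epsilon_j$. For (2), a general member of a divisible multiple of $\rho^*(D+H)$ misses the finite set $\rho^{-1}(t)$, and we push it forward. ∎

## §2 Line bundles of degree zero

The following form of the Hodge index theorem is essentially the case $\mathcal O\oplus L$ of the relative Bogomolov inequality in [Moriwaki98]. We give a direct proof by determinants, in the manner of [Faltings93].

**2.1 Lemma.** *Let $T$ be a normal projective variety, $T^\circ\subset T$ a big open set, and $q:S\to T^\circ$ a flat projective morphism of relative dimension one. Suppose that the fibre $S_t$ over $t\in T^\circ$ is smooth and connected. If $L\in\operatorname{Pic}(S)_{\mathbb Q}$ has degree zero on $S_t$, then $-q_*(L^2)$ is weakly positive at $t$.*

*Proof.* We may assume that $L$ is a line bundle. Let $p$ be the genus of $S_t$. Choose a very ample $P$ on $S$ of degree $d\ge 2p-1$ on $S_t$. A general member of $|P^{\otimes2}|$ is finite and étale of degree $2d$ over a neighbourhood of $t$.

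By (1.1.2) we may replace $T$ by its normalization in a field that splits this cover. We then have sections $\sigma_0,\dots,\sigma_d$ near $t$, distinct at $t$. They extend in codimension one by properness, so after shrinking $T^\circ$ they are defined on $T^\circ$.

Put $L_n=L^{\otimes n}\otimes P$. Then $H^1(S_t,L_n)=0$, and evaluation at the $d+1$ points $\sigma_i(t)$ is injective on $H^0(S_t,L_n)$. So for some subset $I$ of indices, evaluation at the points of $I$ is bijective. Fix a set $I$ that works for infinitely many $n$. For these $n$ consider
$$Rq_*L_n\longrightarrow\bigoplus_{i\in I}\sigma_i^*L_n .$$
Its cone is locally a map between two vector bundles of equal rank, and this map is an isomorphism at $t$. The determinant is a section on $T^\circ$, non-zero at $t$, of a line bundle of class
$$\sum_{i\in I}\sigma_i^*L_n-c_1(Rq_*L_n)=-\frac{n^2}{2}\,q_*(L^2)+nD_1+D_2 .$$
Here $D_1,D_2$ are $\mathbb Q$-Cartier on $T^\circ$ and independent of $n$. Divide by $n^2$ and apply (1.1.1). ∎

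## §3 Two divisors on the square of a family

Let $f:X\to T$ be a stable family with smooth generic fibre over a normal projective variety of positive dimension. We call it *simple* if, for each prime divisor $Z\subset T\setminus U$, the fibre over the generic point of $Z$ is of one of two types:

- **(I)** a geometrically irreducible curve with one node;
- **(II)** two smooth geometrically irreducible curves $C_1,C_2$, of genera $g_1,g_2$, meeting in $r\ge1$ nodes of the same thickness $\ell$.

Throughout this section the family is simple. For $Z$ of type (II) put
$$a_i=g_i+\frac{r-1}2,\qquad d=d_1=-d_2=\frac{g_2-g_1}{g-1},$$
$$\gamma=g_1+g_2+\frac{2g_1^2}{a_1}+\frac{2g_2^2}{a_2}-3(g-1)d^2 .$$
Then $a_1+a_2=g$ and $\deg\omega|_{C_i}=2a_i-1=(g-1)(1-d_i)$. Stability gives $a_i\ge1$.

**3.1 Lemma.** *If $r=1$, then $\gamma=3(4g_1g_2-g)/(g-1)$. If $r\ge2$ and $(g_1,g_2)\ne(0,0)$, then $\gamma>0$.*

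*Proof.* For $r=1$ we have $a_i=g_i$ and $(g-1)^2d^2=g^2-4g_1g_2$. For $r\ge2$, say $g_2\ge g_1$. Then $0<g_2<a_2\le g-1$, so
$$g_2+\frac{2g_2^2}{a_2}>\frac{3g_2^2}{g-1}\ge3(g-1)d^2 .\qquad∎$$

Choose a big open set $T^\circ\supset U$ in which the divisors $Z$ are smooth, Cartier and disjoint, and along each of which the fibres have constant type and thickness. For $Z$ of type (II) we also write $C_i$ for the corresponding divisor on $X$ over $T^\circ$. The divisor $\ell C_i$ is Cartier.

The square $Y_0=X\times_TX$ is normal, with projections $p_1,p_2$. Over $T^\circ$, let $Y$ be the blowup of $Y_0$ along the diagonal and along the ideals
$$p_1^*\mathcal O(-\ell C_1)+p_2^*\mathcal O(-\ell C_2),$$
one for each $Z$ of type (II). Write $\pi:Y\to T^\circ$ for the projection.

These ideals are invertible except at pairs of nodes. There $Y_0$ has equations $xy=x'y'=s^\ell$, and the ideals are $(x-x',y-y')$ and $(y,x')$. Where both occur they have the same blowup. One of its two symmetric charts is
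$$y=zx',\qquad y'=zx,\qquad zxx'=s^\ell. \tag{3.2}$$
So $\pi$ is flat and $Y\to Y_0$ is small. The diagonal becomes a Cartier divisor $\Delta$, given in (3.2) by $x=x'$.

Over $Z$ of type (II), the components of $Y$ are the strict transforms $Y_{ij}$ of $C_i\times C_j$. We read off the following from (3.2).

- $Y_{ii}\cong C_i\times C_i$, and $\Delta$ restricts to its diagonal.
- The divisors $E_i=\ell Y_{ii}$ are Cartier and disjoint.
- $E_1-E_2=p_1^*(\ell C_1)+p_2^*(\ell C_1)-\ell\pi^*Z$.

Let $h$ be the sum of the two fibre classes on the surface $C_i\times C_i$. It follows that $E_i$ restricts numerically to $-rh$ there.

Put $u=(p_1^*\omega+p_2^*\omega)/(2g-2)$ and $\bar\kappa=\kappa/(g-1)^2$. On a fibre of $\pi$ we have $u^2=u\Delta=2$ and $\Delta^2=2-2g$. Moreover
$$\pi_*u^3=\tfrac32\bar\kappa,\quad \pi_*(u^2\Delta)=\bar\kappa,\quad \pi_*(u\Delta^2)=-(g-1)\bar\kappa,\quad \pi_*\Delta^3=\kappa-\delta. \tag{3.3}$$
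The first two formulas are clear. For the others (compare [Ran05]), $\Delta$ is the blowup of $X$ along the ideals $(x,y)$ of the nodes. Its exceptional divisor $G$ has self-intersection $-\ell$ at a node of thickness $\ell$. Since $dx=x\cdot dx/x$, we have $\mathcal O(-\Delta)|_\Delta=\omega(-G)$, and the formulas follow.

We now define
$$A_0=(g+1)u-\Delta-\tfrac12\pi^*\bar\kappa,\qquad M_0=2u-\Delta,$$
$$A=A_0-\sum_Z\frac1r\Big(\frac{d^2}2\,\ell\pi^*Z+\sum_{i=1}^2\big(\tfrac12+d_i\big)E_i\Big),\qquad
M=M_0-\sum_Z\frac1r\sum_{i=1}^2\Big(d_i+\frac{g_i}{a_i}\Big)E_i ,$$
where $Z$ runs over the divisors of type (II). On a fibre of $\pi$,
$$A^2=2g(g-1),\qquad MA=0,\qquad M^2=2-2g. \tag{3.4}$$
As $Y\to Y_0$ is small, $A$ is also a class on $Y_0$.

**3.5 Lemma.** *The class $A$ is weakly positive at every point of $Y_0$ over $U$.*

*Proof.* Let $Y^\circ\subset Y_0$ be the big open set where $Y_0$ is smooth over $T^\circ$. The curve $q:X\times_TY^\circ\to Y^\circ$ has two tautological sections. The divisor $L_0=\sigma_1+\sigma_2-\omega/(g-1)$ has degree zero on the fibres. Since
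$$q_*(\sigma_i^2)=-p_i^*\omega,\qquad q_*(\sigma_i\omega)=p_i^*\omega,\qquad q_*(\sigma_1\sigma_2)=\Delta,$$
we get $-\frac12q_*(L_0^2)=A_0$.

Over $Y_{ij}$, let $\nu$ be the degree of $L_0$ on $C_1$. It equals $1+d_1$ over $Y_{11}$, $d_1$ over $Y_{12}$ and $Y_{21}$, and $-(1+d_2)$ over $Y_{22}$. Add to $L_0$ the part of $(\nu/r)\,\ell C_1$ that lies over $Y_{ij}$. Because $\ell C_1$ has degree $-r$ on $C_1$, this increases $q_*(L_0^2)$ by $(\ell\nu^2/r)Y_{ij}$.

Doing this for every $Z,i,j$ gives a divisor $L$ with $-\frac12q_*(L^2)=A$. Now apply (2.1). ∎

**3.6 Proposition.**

1. *$M^2\le0$ on each component of the fibre of $\pi$ over the generic point of each $Z$.*
2. *We have*
$$\pi_*(M^2A)=-\frac3{g-1}\,\mu+\sum_{Z:\ r\ge2}\frac{\ell\gamma}{r}\,Z .$$
3. *If $r=1$ for every $Z$ of type (II), then*
$$2\pi_*A^3+(g-3)\,\pi_*(M^2A)=12(g-2)\lambda+\delta_0 .$$

*Proof.* On $C_i\times C_i$ write $[x]=(x+1)h-\Delta$. Then $[x]\cdot[y]=2(xy-g_i)$. The four classes restrict to
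$$A_0=[a_i-\tfrac12-d_i],\qquad A=[a_i],\qquad M_0=[-d_i],\qquad M=[g_i/a_i].$$
In particular $MA=0$ on $C_i\times C_i$.

(1) For type (I) the fibre is integral and (3.4) applies. For type (II), on $Y_{ii}$ we have $M^2=2g_i^2/a_i^2-2g_i\le0$. By (3.4) and symmetry, on $Y_{12}$ and $Y_{21}$ we have
$$M^2=2-r-g_1^2/a_1^2-g_2^2/a_2^2 .$$
This is $-1$ if $r=1$, and is at most $0$ if $r\ge2$.

(2) From (3.3) and (3.4),
$$\pi_*(M_0^2A_0)=-\frac{2g+1}{g-1}\,\kappa+\delta=-\frac3{g-1}\big((8g+4)\lambda-g\delta\big).$$
Write $M^2A-M_0^2A_0=(M-M_0)(M+M_0)A+M_0^2(A-A_0)$. Note that $\sum d_ig_i=-(g-1)d^2$. The coefficient of $(\ell/r)Z$ in the pushforward of the first term is
$$\sum_i2a_i\Big(d_i+\frac{g_i}{a_i}\Big)^2=\sum_i\frac{2g_i^2}{a_i}-2(g-2)d^2 .$$
In that of the second it is
$$(g-1)d^2-\sum_i\big(\tfrac12+d_i\big)(2d^2-2g_i)=g_1+g_2-(g+1)d^2 .$$
These add up to $\gamma$. By (3.1), the divisors with $r=1$ convert $(8g+4)\lambda-g\delta$ into $\mu$.

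(3) From (3.3) and (3.4), $\pi_*A_0^3=\frac{3g^2-8g-1}{2(g-1)}\kappa+\delta$. Hence
$$2\pi_*A_0^3+(g-3)\pi_*(M_0^2A_0)=(g-2)\kappa+(g-1)\delta=12(g-2)\lambda+\delta .$$
Put $v_i=\frac12+d_i$. The coefficient of $\ell Z$ in the pushforward of $A^3-A_0^3=(A-A_0)(A^2+AA_0+A_0^2)$ is
$$\beta=-3g(g-1)d^2-\sum_i2v_i\big(3g_i^2-3g_iv_i+v_i^2-3g_i\big).$$
Substituting $g_i=\frac12(g-(g-1)d_i)$ gives
$$2\beta=3(g-1)(g-3)d^2-(3g^2-9g+1).$$
Since $\gamma=3g-3(g-1)d^2$, we get $2\beta+(g-3)\gamma=-1$. This replaces $\delta$ by $\delta_0$. ∎

## §4 Weak positivity

**4.1 Theorem.** *For a simple family, the class*
$$\mu-\frac{g-1}{3}\sum_{Z:\ r\ge2}\frac{\ell\gamma}{r}\,Z$$
*is weakly positive at every $t\in U$.*

*Proof.* By (3.6.2) we must show that $-\pi_*(M^2A)$ is weakly positive at $t$. Fix a very ample $H$ on $Y_0$, and let $0<\epsilon\le1$ be rational.

By (3.5) and quasi-compactness, some multiple of $A+\frac\epsilon2H$ has no base point over $U$. So for divisible $m$ the system $|m(A+\epsilon H)|$ embeds $\pi^{-1}(U)$. By Bertini's theorems, a general member has the form
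$$S+m\sum_Vb_VV,\qquad b_V\ge0,$$
where $S$ is integral and dominates $T$, and $S_t$ is a smooth connected curve. Here $V$ runs over the finitely many prime divisors of $Y_0$ that lie over $T\setminus U$. Taking degrees with respect to $H$ shows that the $b_V$ are bounded independently of $\epsilon$.

We regard $S$ as a divisor on $Y$. It is flat over $t$ and over all points of codimension one, hence over a big open set containing $t$.

Let $M_\epsilon=M-x_\epsilon H$, where
$$x_\epsilon=\frac{\epsilon\,MH}{H(A+\epsilon H)}$$
is computed on the surface $Y_t$. There $A$ is nef and big, so $AH>0$ and $x_\epsilon=O(\epsilon)$. Since $MA=0$ on $Y_t$, the class $M_\epsilon$ has degree zero on $S_t$. By (2.1), the class
$$-\frac1m\pi_*(M_\epsilon^2S)=-\pi_*\big(M_\epsilon^2(A+\epsilon H)\big)+\sum_Vb_V\,\pi_*(M_\epsilon^2V)$$
is weakly positive at $t$.

By (3.6.1), each $-\pi_*(M^2V)$ is an effective divisor supported outside $U$. Add $b_V$ times this divisor, for every $V$. The result is still weakly positive at $t$. It differs from $-\pi_*(M^2A)$ by a combination, with coefficients $O(\epsilon)$, of finitely many fixed classes that are $\mathbb Q$-Cartier on $U$. Now apply (1.1.1). ∎

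*Proof of (0.2) and (0.3).* There is a normal projective variety $T$, finite and surjective over $\overline M_g$, that carries a stable family inducing this map [deJong96, 2.24]. The fibre over the generic point of each boundary divisor has one node. After a further finite base change its components are geometrically irreducible. The family is then simple, with $r=1$ throughout. So (4.1) and (1.1.2) give (0.2), and (0.3) follows. ∎

## §5 The case of equality

Let $X\to B$ be as in (0.4). The sign of $\mu\cdot B$ and the set of fibres depend only on the image of $B$ in $\overline M_g$. We may therefore replace $B$ by any curve with the same image.

A *splitting of type $(g_1,g_2,r)$* of a stable curve is a decomposition into two connected subcurves, of arithmetic genera $g_1,g_2$, that meet in $r$ nodes.

**5.1 Proposition.** *If a fibre has a splitting with $r\ge2$ and $(g_1,g_2)\ne(0,0)$, then $\mu\cdot B>0$.*

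*Proof.* Let $\Sigma$ be the closed substack of curves that admit a splitting of this type. Étale locally, let $t_e$ be the smoothing parameters of the nodes. The ideal $I$ of $\Sigma$ is the intersection of the ideals $(t_e:e\in b)$, where $b$ runs over the node sets of such splittings.

For divisible $m$, the Newton polyhedron of the symbolic power $I^{(m)}$ is
$$\Big\{\alpha\ge0:\ \sum_{e\in b}\alpha_e\ge m\ \text{ for all }b\Big\}.$$
The exceptional divisors of the normalized blowup of $I^{(m)}$ correspond to the non-coordinate facets. So they lie over the generic point of $\Sigma$, where this is the ordinary blowup. Along them the $r$ nodes have equal thickness.

A suitable normal projective variety $T$, finite over this blowup, therefore carries a simple family. The divisors $Z$ with $r\ge2$ all have the given type. Their sum $E=\sum\ell Z$ is $1/m$ times the Cartier divisor defined by $I^{(m)}$, and its support is the whole preimage of $\Sigma$.

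Lift $B$ to $T$. It meets both $U$ and $E$, so (4.1) and (3.1) give
$$\mu\cdot B\ge\frac{(g-1)\gamma}{3r}\,E\cdot B>0.\qquad∎$$

**5.2 Corollary.** *If $\mu\cdot B=0$, then each fibre is tree-like or consists of two smooth rational curves meeting in $g+1$ points.*

*Proof.* Every node joining distinct components belongs to some splitting: include it in a spanning tree of the dual graph and delete it. So a fibre whose splittings all have $r=1$ is tree-like.

Otherwise, by (5.1), the fibre splits into two trees of smooth rational curves. Suppose one tree is reducible. It has two leaves, and by stability each meets the other tree at least twice. One leaf and its complement then form a splitting with $r\ge3$ in which the complement has positive genus. This contradicts (5.1). ∎

The curves in (5.2) are those at which the height jump of the Ceresa cycle vanishes [deJongShokrieh21, Theorem B].

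Now take $T$ as in the proof of (0.2), and blow up the diagonal of $Y_0$ over all of $T$. Over $T^\circ$ this is the variety $Y$ of §3, and we keep that name. It is a small modification of $Y_0$.

The chart (3.2) remains valid with $s^\ell$ replaced by the smoothing parameter of the node. So $Y$ is flat over $T$, and is pulled back from the same construction over the moduli stack, whose total space is smooth. Hence $A$ and $M$ extend to $\mathbb Q$-Cartier divisors on $Y$, and (3.6.2) and (3.6.3) hold in $\operatorname{Pic}(T)_{\mathbb Q}$.

Near a fibre $X_b$, a separating node with sides $R,R'$ gives disjoint Cartier divisors $E_R,E_{R'}$. On the fibre $Y_b$ we have
$$E_R-E_{R'}\equiv p_1^*\mathcal O(R)+p_2^*\mathcal O(R).$$
Here $\mathcal O(R)$ has degree $-1$ on the component of $R$ through the node, $+1$ on that of $R'$, and $0$ elsewhere. Put $d_R=1-\deg(\omega|_R)/(g-1)$. Summing over both sides of all separating nodes, we have on $Y_b$
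$$A\equiv(g+1)u-\Delta-\sum_R\big(\tfrac12+d_R\big)E_R .$$

**5.3 Lemma.** *If $X_b$ is one of the curves in (5.2), then $A$ is nef on $Y_b$.*

*Proof.* Suppose first that $X_b$ is tree-like. Let $C,C'$ be components, of arithmetic genera $p,p'$, and let $W\subset Y_b$ be the strict transform of $C\times C'$.

We compute the degree of $A$ on $C\times\{y\}$, for general $y\in C'$. Let $R_1,\dots,R_n$ be the connected subcurves attached to $C$. Put $K=\deg\omega|_C=2p-2+n$, so that $\sum(1-d_{R_j})=2-K/(g-1)$. The node leading to $R_j$ contributes $\frac12-d_{R_j}$ if $y\notin R_j$, and one less if $y\in R_j$. The term $-\Delta$ contributes $-1$ if $y\in C$, and $0$ otherwise. The degree is therefore
$$\frac K2+\frac K{g-1}+\sum_j\big(\tfrac12-d_{R_j}\big)-1=p .$$

Let $C\ne C'$. Then $W$ is $C\times C'$, blown up at one point if $C$ and $C'$ meet. By the relations above, $A|_W$ is a combination of the two fibre classes and the exceptional curve. Its degree on that curve is $1-(\frac12+d_R)-(\frac12+d_{R'})=0$. So $A|_W$ is pulled back from a class of bidegree $(p,p')$, and is nef.

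Let $C=C'$. For each separating node, one of $E_R,E_{R'}$ misses $W$. So $A|_W\equiv p_1^*P+p_2^*P-\Delta$ for any line bundle $P$ of degree $p+1$ on $C$. This class is positive on the exceptional curves.

The general point of any other curve $\Gamma\subset W$ determines a subscheme $\zeta\subset C$ of length two. Start with $P$ of large degree and subtract general points. Since $C$ is integral, we reach a $P$ of degree $p+1$ such that $P\otimes I_\zeta$ has no cohomology. Let $s_1,s_2$ be a basis of $H^0(P)\cong H^0(P|_\zeta)$. Then $s_1\boxtimes s_2-s_2\boxtimes s_1$ is a section of $p_1^*P+p_2^*P-\Delta$ that does not vanish identically on $\Gamma$. So $A\cdot\Gamma\ge0$.

Finally, let $X_b=C_1\cup C_2$ consist of two rational curves. On $C_i\times C_i$ we have $A\equiv\frac{g-1}2h$. The other two components are blowups of $\mathbb P^1\times\mathbb P^1$ at $g+1$ points. On each, $A$ is half the sum of the strict transforms of the $2g+2$ rulings through these points. It has degree $\frac{g-1}2$ on each of those curves, so it is nef. ∎

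The next lemma is a form of the equality case of the Hodge index theorem; compare [Luo90].

**5.4 Lemma.** *Let $A$ be a nef and big $\mathbb Q$-divisor on a smooth projective threefold. Suppose that $ADD'=0$ for all divisors $D'$. Then $D$ is numerically a combination of prime divisors on which $A$ is numerically trivial.*

*Proof.* Write $A\equiv H+\sum c_jD_j$, with $H$ ample, $c_j>0$ and $D_j$ prime. Call $D_j$ *null* if $A|_{D_j}\equiv0$. By the Hodge index theorem, the form $(D,D')\mapsto HDD'$ is negative definite on the orthogonal complement of $A$. This complement contains $D$ and the null $D_j$.

Subtract from $D$ its orthogonal projection to the span of the null $D_j$. The hypothesis on $D$ is unchanged, and now $HDD_j=0$ for every null $D_j$.

On each surface $D_j$, the class $D$ is thus orthogonal to a nef class that is not numerically trivial: to $H$ if $D_j$ is null, and to $A$ otherwise. So $D^2D_j\le0$. Hence
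$$0=D^2A\le D^2H\le0,$$
and $D\equiv0$. ∎

*Proof of (0.4).* Suppose that $\mu\cdot B=0$. By (5.1), no fibre has a splitting with $r=2$. We show that the generic fibre is hyperelliptic.

Lift $B$ to $T$ and consider the threefold $Y_B=Y\times_TB$. By (3.5), $A$ is non-negative on the curves of $Y_B$ that meet a smooth fibre. By (5.2) and (5.3) it is non-negative on the remaining curves. So $A$ is nef.

By (3.6) we have $M^2A=0$ and $2A^3=12(g-2)\lambda+\delta_0$ on $Y_B$. Now $12\lambda=\kappa+\delta>0$, because $\kappa$ is ample on $\overline M_g$ [Mumford77]. So $A$ is also big.

Pull back to a smooth projective alteration $W\to Y_B$ [deJong96], and let $F$ be the pullback of a general point of $B$. By (3.4),
$$A^2F>0,\qquad MAF=0,\qquad M^2F<0 .$$
Choose $x$ so that $D=M-xF$ satisfies $A^2D=0$. Then $AD^2=0$. The form $(D,D')\mapsto ADD'$ is a limit of forms of signature $(1,\rho-1)$, where $\rho$ is the Picard number of $W$, and $A^3>0$. So it is negative semidefinite on the orthogonal complement of $A$. It follows that $ADD'=0$ for all $D'$. By (5.4), $D\equiv\sum x_jD_j$ with $A|_{D_j}\equiv0$.

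Suppose that the general fibre $C$ is not hyperelliptic. Then the sum map from $C\times C$ to $\operatorname{Pic}^2C$ is finite. Numerically, $A=(g+1)h-\Delta$ is the pullback of the theta divisor, so it is ample on $C\times C$. Every component of $D_j\cap F$ is therefore contracted in $Y_B$. Thus
$$M^2F=MDF=\sum x_j\,MD_jF=0,$$
a contradiction.

Conversely, a hyperelliptic family satisfies
$$(8g+4)\lambda=g\xi_0+\sum_{i\ge1}2(i+1)(g-i)\xi_i+\sum_{j\ge1}4j(g-j)\delta_j,\qquad\delta_0=\xi_0+2\sum_{i\ge1}\xi_i .$$
This is [CornalbaHarris88, 4.7], proved in all characteristics in [Yamaki04, 1.7]. For $i\ge1$, the term $\xi_i$ counts conjugate pairs of nodes that form a splitting of type $(i,g-1-i,2)$. If there are no splittings with $r=2$, the identity reads $\mu\cdot B=0$. ∎

## §6 The Moriwaki cone and the Gross–Schoen cycle

*Proof of (0.5).* The inequalities say that $a\ge0$ and that $D-\frac a{8g+4}\mu$ is an effective combination of boundary classes. So (0.2) gives the first assertion. Strict inequalities survive the subtraction of a small ample class, which gives the second.

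For the converse we use the curves of [Moriwaki98, Lemma 4.1], whose construction is valid in characteristic other than $2$ (see [CLV16]). One is a complete curve in $M_g$. For each $i\ge0$ there is also a hyperelliptic family whose singular fibres are one-nodal curves in $\Delta_i$, with at least one such fibre. By (0.4), $\mu$ has degree zero on these families. Intersecting $D$ with all these curves gives the inequalities. ∎

*Proof of (0.6).* By [Zhang10, Theorem 1.3.1],
$$\langle\Delta_\xi,\Delta_\xi\rangle=\frac{2g+1}{2g-2}\,(\kappa-\varepsilon)-\varphi ,$$
where $\varepsilon$ and $\varphi$ are sums of invariants of the reduction graphs. For tree-like fibres these sums are [Zhang10, §§4.3–4.4]
$$\varepsilon=\frac{g-1}{3g}\,\delta_0+\sum_{i\ge1}\Big(\frac{4i(g-i)}g-1\Big)\delta_i,\qquad
\varphi=\frac{g-1}{6g}\,\delta_0+\sum_{i\ge1}\frac{2i(g-i)}g\,\delta_i .$$
Substituting $\kappa=12\lambda-\delta$ gives
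$$\langle\Delta_\xi,\Delta_\xi\rangle=\frac3{2(g-1)}\,\mu\cdot B .$$
A tree-like curve has no splitting with $r=2$, so (0.3) and (0.4) give the first assertion. For a hyperelliptic curve, $\Delta_\xi$ vanishes in the Chow group with rational coefficients [GrossSchoen95]. Finally, the Jacobian has good reduction exactly where the fibre is of compact type, and such fibres are tree-like. ∎
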